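\documentclass[leqno,10pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Construction}[Theorem]{Construction}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathfrak{C}}
\newcommand{\et}{\textup{\'et}}
\newcommand{\Cat}{\operatorname{Cat}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\QC}{\operatorname{QC}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\RMod}{\operatorname{RMod}}
\newcommand{\sMod}{\underline{\operatorname{RMod}}}
\newcommand{\Fun}{\operatorname{Fun}}
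\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gl}{\operatorname{Gl}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title{Rigid generators for sheaves of $2$-categories and Azumaya monoidal categories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper we prove a local-to-global principle for sheaves of linear $(\infty,2)$-categories. It implies that, in characteristic zero, every class in $H^3_{\et}(X,\Gm)$ comes from an Azumaya monoidal category. All schemes are quasi-compact and quasi-separated schemes over $\QQ$.

We begin one categorical level lower. Building on Thomason--Trobaugh \cite{TT}, Neeman \cite{Ne} and Bondal--Van den Bergh \cite{BV}, To\"en \cite{To} proved that a sheaf of linear categories which is locally the category of modules over a dg algebra is globally of that form (see also \cite{AG}). For twisted sheaves, this says that every class in $H^2_{\et}(X,\Gm)$, torsion or not, comes from a derived Azumaya algebra. It solves the derived version of Grothendieck's problem on the Brauer group.

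At the next level, sheaves of categories on $X$ form the $(\infty,2)$-category of modules over $\QC(X)=\Ind\Perf(X)$ \cite{Gai}. The basic finiteness property here is \emph{rigidity}: every object of $\Perf(X)$ has duals. Iwanari \cite{Iw} determined the deformations of a $t$-structured version of this $(\infty,2)$-category. For a smooth variety, the first order deformations form the group $H^1(X,T_X)\oplus H^3(X,\OO_X)$. The second summand is also the group of infinitesimal $2$-gerbes. After a twist by a $2$-gerbe, the object $\QC(X)$ exists only locally, and no rigid monoidal category is in sight. This raises the following question:
\begin{center}
If a sheaf of $2$-categories is locally described by a rigid monoidal category,\\ is it globally described by one?
\end{center}
The difficulty lies in the word ``rigid''. In the presentable setting one can add up the direct images of local generators, but the resulting monoidal category usually has a noncompact unit.

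\vspace{2mm}
{\it The local-to-global principle.}
Let $\Cat_U$ be the $\infty$-category of small idempotent complete stable $\Perf(U)$-linear categories. A sheaf of $2$-categories on $X$ is an \'etale sheaf of modules over $U\mapsto\Cat_U$. A monoidal category $M$ over $X$ gives the example $\sMod_M:U\mapsto \RMod_{M_U}(\Cat_U)$. We answer the question affirmatively (see Section~\ref{sheafsec} for the definitions):

\begin{Theorem}\label{main1}
Let $\CC$ be a sheaf of $2$-categories on $X$. Suppose that \'etale locally on $X$ it is the sheaf of modules over a rigid monoidal category. Then $\CC\simeq\sMod_M$ for a rigid monoidal category $M$ over $X$.
\end{Theorem}

There is no regularity or projectivity assumption on $X$. The local monoidal categories need not be symmetric, smooth or proper.

\vspace{2mm}
{\it Azumaya monoidal categories.}
A monoidal category $M$ over $X$ is \emph{Azumaya} if it is smooth and proper over $X$, no fiber of it is zero, and the two-sided action $M\otimes_XM^{\textup{rev}}\to\End_X(M)$ is an equivalence. A class $\alpha\in H^3_{\et}(X,\Gm)$ determines a sheaf $\Cat^\alpha$, whose sections are the $\alpha$-twisted sheaves of categories.

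\begin{Theorem}\label{main2}
Let $\alpha\in H^3_{\et}(X,\Gm)$ be any class. There is a smooth and proper $\alpha$-twisted sheaf of categories on $X$ with no zero fiber. Its endomorphisms form a rigid Azumaya monoidal category $M$, and $\Cat^\alpha\simeq\sMod_M$.
\end{Theorem}

The relation between higher Brauer groups and \'etale cohomology was raised by Haugseng \cite{Ha}. Over a field, Sanford and Snyder \cite{SS} represent $H^3(-,\Gm)$ by invertible fusion categories. Their setting is that of classes split by a finite Galois cover. Such classes are torsion, and on a simply connected scheme they are zero. Theorem~\ref{main2} has no such restriction. It also leads to a classification of locally trivial rigid Azumaya monoidal categories up to Morita equivalence (Corollary~\ref{classify}).

\vspace{2mm}
{\it Deformations of categorified sheaves.}
Infinitesimal $2$-gerbes are never torsion unless they are zero, and Theorem~\ref{main2} applies to them. It shows that the corresponding deformations of the $(\infty,2)$-category of sheaves of categories come from monoidal deformations, once $\Perf(X)$ is replaced by a Morita equivalent rigid monoidal category (Corollary~\ref{deform}). This bears on the comparison, proposed in \cite{Iw}, between deformations of algebras and of their higher module categories.

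\vspace{2mm}
{\it The method.}
Theorem~\ref{main1} amounts to finding a global object of $\CC$ which is locally a smooth and proper generator. Two steps of the $1$-categorical proof break down.

The first is Thomason's observation that $F\oplus F[1]$ extends from an open subset for every perfect complex $F$. A smooth and proper family of categories with nontrivial local monodromy does not extend, whatever summand is added to it. Our substitute for $F\oplus F[1]$ is the tensor product with a phantom category. We show that two local generators, tensored with a suitable phantom, give two semiorthogonal decompositions of a single category on the overlap. That category extends to both open sets.

The second is the direct image along a finite flat cover, which destroys smoothness when the cover is ramified. We embed the cover in an affine space and replace its structure sheaf by a smooth and proper category supported on it. The direct image of this category is smooth because affine space is smooth, and proper because the support is finite.

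Several ideas are borrowed. Phantoms go back to \cite{GO}, and we use the one found by Krah \cite{Kr}. Efimov \cite{Ef} embedded phantoms into categories with a full exceptional collection by a finiteness obstruction argument; Proposition~\ref{embed} is a relative form of his theorem. The computations with idempotents in Section~\ref{nullsec} follow Cuntz's treatment of purely infinite algebras \cite{Cu}. Splitting algebras were used for the classical Brauer problem by Gabber \cite{Ga}.

We leave two questions open. Our generators are built from phantoms, and it would be interesting to know which classes $\alpha$ admit a generator with nonzero Hochschild homology. We also do not know the right statement for sheaves of $(\infty,n)$-categories with $n\ge3$.

\vspace{2mm}
Section~\ref{pre} contains the conventions and the results quoted from the literature. Section~\ref{satsec} studies smooth and proper modules over a rigid monoidal category. Sections~\ref{nullsec} and~\ref{pointsec} overcome the two difficulties above. Theorem~\ref{main1} is proved in Section~\ref{ltgsec}, and the applications are in Section~\ref{azsec}.

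\section{Preliminaries}\label{pre}

\subsection{Notation}
Categories are $\infty$-categories, and we follow \cite{HA}.

\begin{itemize}
\item A \emph{base} $U$ is a scheme or a commutative dg $\QQ$-algebra. We write $C_V$ for the base change of $C\in\Cat_U$ to $V$.
\item A \emph{localization} $U_0$ of $U$ is a quasi-compact open subscheme or, for a dg algebra, the result of inverting a cocycle of even degree.
\item A \emph{monoidal category over $U$} is an associative algebra $M$ in $\Cat_U$. It is \emph{rigid} if every object has a left dual and a right dual.
\item An $M$-\emph{module} is a right module in $\Cat_U$, and $\RMod_M$ is the category of these. Functors and submodules are $M$-linear. The functors from $A$ to $B$ form $\Fun_M(A,B)\in\Cat_U$.
\item $\Hom$ denotes the mapping complex. A set of objects \emph{generates} the smallest thick subcategory containing it.
\item In a semiorthogonal decomposition $\langle Y,Z\rangle$ we have $\Hom(Z,Y)=0$.
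\item A closed subset $Z$ of a scheme $U$ is always assumed to have quasi-compact complement. For $C\in\Cat_U$, the kernel of $C\to C_{U\setminus Z}$ is denoted by $C_{[Z]}$.
\end{itemize}

\subsection{Results from the literature}

\begin{Theorem}\label{quoted}
The following hold.
\begin{enumerate}
\item \textup{\cite{Th}} Let $T'$ be a strictly full triangulated subcategory of an essentially small triangulated category $T$. Suppose that $T'$ is dense, that is, every object of $T$ is a summand of an object of $T'$. Then $T'$ contains every object whose class in $K_0(T)$ is zero.
\item \textup{\cite{Th}} A perfect complex with support $Z$ on a scheme $U$ generates $\Perf(U)_{[Z]}$ as a thick tensor ideal.
\item \textup{\cite{TT,Ne}} Let $U_0$ be a localization of $U$ and let $C\in\Cat_U$. Then $C_{U_0}$ is the idempotent completion of a Verdier quotient of $C$. If $U_0=U\setminus Z$, then $C_{[Z]}$ is generated by $\Perf(U)_{[Z]}\cdot C$.
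\item \textup{(\cite{To}, \cite[Theorem 10.3.2.1]{SAG})} The functor $U\mapsto\Cat_U$ is an \'etale sheaf on schemes.
\end{enumerate}
\end{Theorem}

\begin{Proposition}\label{krah}
There is a nonzero smooth and proper $Q\in\Cat_\QQ$ with $K_0(\End_\QQ(Q))=0$.
\end{Proposition}

\begin{proof}
Krah \cite[Theorem 1.1]{Kr} gives $13$ explicit line bundles on the blow-up of $\mathbf{P}^2_{\mathbf{C}}$ in ten general points which form an exceptional collection that is not full. They are defined over the configuration space of ten points in $\mathbf{P}^2_\QQ$, and they are exceptional over a dense open subset. Over that subset the orthogonal complement is a smooth and proper family. Its support is closed and contains the general point, so every fiber is nonzero.

Let $Y$ be the blow-up at a rational point of this open subset, and let $Q\subset\Perf(Y)$ be the complement. Since $Y$ has a full exceptional collection of length $13$, we have $K_0(Q)=0$. The category $\End_\QQ(Q)\simeq Q^{op}\otimes Q$ is a semiorthogonal component of $\Perf(Y)^{op}\otimes Q$, whose $K_0$ is $K_0(Q)^{13}=0$.
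\end{proof}

\subsection{Sheaves of $2$-categories}\label{sheafsec}
We use the site of finitely presented $X$-schemes with the \'etale topology.

\begin{Definition}
A \emph{sheaf of $2$-categories} on $X$ is a sheaf $\CC$ of categories with a module structure over the sheaf of symmetric monoidal categories $U\mapsto\Cat_U$.

An object $G\in\CC(U)$ is a \emph{rigid generator} if there are a rigid monoidal category $M$ over $U$ and an equivalence $\sMod_M\simeq\CC|_U$ of sheaves of $2$-categories which carries $M$ to $G$. We call $\CC$ \emph{rigid} if it has a rigid generator over $X$.
\end{Definition}

If $\CC$ is locally rigid and $Z\subset X$ is closed, we write $\CC_{[Z]}$ for the subsheaf of objects which vanish away from $Z$.

\begin{Lemma}\label{local}
An object which is \'etale locally a rigid generator is a rigid generator.
\end{Lemma}

\begin{proof}
The assignment $M\mapsto(\sMod_M,M)$ embeds the space of monoidal categories over $U$ fully faithfully into the space of pointed sheaves of $2$-categories on $U$ \cite[4.8.5.5]{HA}. Both spaces satisfy \'etale descent in $U$, the first by Theorem~\ref{quoted}(4). Hence lying in the image is a local condition. Rigidity is local as well, because an object of a limit of monoidal categories has duals if its components do.
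\end{proof}

\section{Saturated module categories}\label{satsec}

In this section $M$ is a rigid monoidal category over a base $U$. The results are familiar for $M=\Perf(U)$. We give proofs because we need them for noncommutative $M$.

\subsection{Duality and adjoints}
For modules $A$ and $B$, let $\Fun^L(A,B)$ be the category of colimit-preserving $M$-linear functors $\Ind A\to\Ind B$. Thus $\Fun_M(A,B)$ consists of those which preserve compact objects. By rigidity, the right adjoint $f^R$ of $f\in\Fun_M(A,B)$ belongs to $\Fun^L(B,A)$. It satisfies
\begin{equation}\label{adj}
\Hom(h\circ f^R,k)\simeq\Hom(h,k\circ f).
\end{equation}
We identify an object $a\in A$ with the functor $M\to A$, $m\mapsto a\cdot m$. By \eqref{adj}, the functors $b\circ a^R$ with $a\in A$ and $b\in B$ are compact generators of $\Fun^L(A,B)$.

\begin{Definition}
A module $A$ is \emph{proper} if every $a^R$ preserves compact objects, and \emph{smooth} if $\id_A$ is compact in $\Fun^L(A,A)$. It is \emph{saturated} if it is smooth and proper.
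\end{Definition}

For $M=\Perf(U)$ these are the usual notions.

\begin{Lemma}\label{dual}
The following hold.
\begin{enumerate}
\item If $A$ is saturated, $\Fun_M(A,B)$ is the category of compact objects of $\Fun^L(A,B)$.
\item A module $A$ is saturated if and only if it is dualizable, that is, $B\otimes_M\Fun_M(A,M)\to\Fun_M(A,B)$ is an equivalence for all $B$. Equivalently, $\Fun_M(A,-)$ preserves colimits and is $\Cat_U$-linear.
\item Every functor between saturated modules has a left adjoint and a right adjoint. In particular, $\End_M(A)$ is rigid if $A$ is saturated.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) The generators $b\circ a^R$ preserve compact objects by properness. Conversely, $\id_A$ lies in the thick subcategory generated by the functors $a'\circ a^R$. Hence $f\in\Fun_M(A,B)$ lies in the one generated by the $f(a')\circ a^R$, and is compact.

(2) Let $A$ be saturated. Only finitely many objects are needed to generate $\id_A$ as in (1); let $a$ be their sum. Then $a^R$ is conservative, so $\Ind A$ is the category of modules over the algebra $a^Ra$ in $\Ind M$. It is therefore dualizable over $\Ind M$ \cite[4.8.4.8]{HA}. Passing to compact objects and using (1) shows that $A$ is dualizable.

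Conversely, if $A$ is dualizable, the Ind-completed duality data give $\Fun^L(A,B)\simeq\Ind\Fun_M(A,B)$. Thus $\id_A$ is compact, and the compact functors $a^R$ preserve compact objects. The last formulation follows from the bar resolution of $B$.

(3) Let $f:A\to B$. Since $\Hom(f^R,k)\simeq\Hom(\id_A,k\circ f)$, the functor $f^R$ is compact, so it lies in $\Fun_M(B,A)$. We obtain a fully faithful exact functor
\[
\Fun_M(A,B)^{op}\to\Fun_M(B,A),\qquad f\mapsto f^R,
\]
and it remains to see that its image generates. For $A=M$, this holds because $\Hom(b^R,k)\simeq\Hom(1,k(b))$, and these complexes detect the vanishing of $k$. For $B=M$, it holds because $\Hom(g^R,y)\simeq\Hom(1,g(y))$ for $y\in\Ind A$, and we may take $g=a^R$ for any $a$. In general, $\Fun_M(B,A)$ is generated by composites $B\to M\to A$, and both factors are right adjoints by these two cases.
\end{proof}

By (2), saturated modules are closed under retracts, base change and tensor product with a saturated object of $\Cat_\QQ$. For saturated $A$, the formation of $\Fun_M(A,B)$ commutes with base change. By (3), a saturated submodule of a saturated module is a semiorthogonal component.

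\subsection{Gluing}
For functors $f:Y\to W$ and $g:Z\to W$, the comma category $(f\downarrow g)$ consists of triples $(y,z,fy\to gz)$. It is a module with a semiorthogonal decomposition $\langle Y,Z\rangle$, whose components are the objects $(y,0)$ and $(0,z)$. For $\phi:Y\to Z$ we put $\Gl(\phi)=(\phi\downarrow\id_Z)$.

\begin{Lemma}
If $Y$, $Z$ and $W$ are saturated, then so is $(f\downarrow g)$.
\end{Lemma}

\begin{proof}
Using the left adjoint of $g$, we reduce to the case of $\Gl(\phi)$. The projections $p_Y$ and $p_Z$ have left adjoints $\lambda_Y(y)=(y,\phi y)$ and $\lambda_Z(z)=(0,z)$, whose images generate. The functors $(\lambda_Yy)^R=y^Rp_Y$ and $(\lambda_Zz)^R=z^Rp_Z$ preserve compact objects, so $\Gl(\phi)$ is proper. The identity is an extension of functors of the form $h\circ\id_Y\circ p_Y$ and $h'\circ\id_Z\circ p_Z$. These are compact by the smoothness of $Y$ and $Z$ and the same two formulas.
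\end{proof}

Every saturated module $\langle Y,Z\rangle$ is of the form $\Gl(\phi)$: take $\phi=\lambda|_Y[-1]$, where $\lambda$ is left adjoint to the inclusion of $Z$. If $Y'\subset Y$ and $Z'\subset Z$ are saturated submodules, then $\langle Y',Z'\rangle\simeq\Gl(\lambda'\phi|_{Y'})$, where $\lambda':Z\to Z'$ is left adjoint to the inclusion.

\begin{Definition}
A saturated module is \emph{tiled} by $A_1,\dots,A_m$ if it has a semiorthogonal decomposition with components equivalent to $A_1,\dots,A_m$.
\end{Definition}

By mutation, the order of the tiles is irrelevant. Mutating $X_2$ through $X_3$ also gives the following rule:
\begin{equation}\label{mut}
\text{a saturated module }\langle X_1,X_2,X_3\rangle\text{ is tiled by }\langle X_1,X_3\rangle\text{ and }X_2.
\end{equation}

\subsection{Morita theory}
For a saturated module $A$, let $I(A)\subset M$ be the thick subcategory generated by the objects $a^Ra'$ with $a,a'\in A$. It is a submodule of $M$. We call $A$ \emph{faithful} if $I(A)=M$. For $M=\Perf(U)$ with $U$ a scheme, Theorem~\ref{quoted}(2) shows that this means that no fiber of $A$ is zero.

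\begin{Lemma}\label{conservative}
Let $A$ be saturated. Then $\Fun_M(A,-)$ is conservative on the modules $B$ which are generated by $B\cdot I(A)$. It is conservative on all modules if and only if $A$ is faithful.
\end{Lemma}

\begin{proof}
Such a module $B$ is generated by the objects $h(a)$ with $h\in\Fun_M(A,B)$ and $a\in A$, because $b\cdot(a^Ra')=(b\circ a^R)(a')$. By \eqref{adj},
\[
\Hom(h(a),h'(a'))\simeq\Hom(h\circ a\circ a'^R,h'),
\]
and the right-hand side is computed in $\Fun_M(A,B)$. So a functor $B\to B'$ inverted by $\Fun_M(A,-)$ is fully faithful on generators and its image generates. It is thus an equivalence.

Every functor $A\to M$ is of the form $a^R$, so it factors through $I(A)$. Hence $\Fun_M(A,-)$ inverts the inclusion $I(A)\to M$. This gives the last assertion.
\end{proof}

\begin{Proposition}\label{morita}
Let $U$ be a scheme.
\begin{enumerate}
\item If $Z\subset U$ is closed and $A$ is a saturated module with $I(A)=M_{[Z]}$, then $A$ is a rigid generator of $(\sMod_M)_{[Z]}$.
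\item The rigid generators of $\sMod_M$ are exactly the faithful saturated modules.
\end{enumerate}
\end{Proposition}

\begin{proof}
(1) Each $a\in A$ is a retract of $a\cdot(a^Ra)$, so $A$ vanishes away from $Z$. On modules which vanish away from $Z$, the functor $\Fun_M(A,-)$ is linear and preserves colimits. It is conservative by Lemma~\ref{conservative} and Theorem~\ref{quoted}(3). By \cite[4.8.5.8]{HA}, it identifies these modules with modules over the rigid monoidal category $\End_M(A)$. The hypotheses and the construction are compatible with base change.

(2) One implication is (1) with $Z=U$. If $A$ is a rigid generator, then $\Fun_M(A,-)$ is identified with a forgetful functor. Lemmas~\ref{dual}(2) and~\ref{conservative} give the other implication.
\end{proof}

\begin{Remark}\label{invariance}
A $\Cat_U$-linear equivalence $\RMod_M\simeq\RMod_{M'}$, with $M$ and $M'$ rigid, induces equivalences of functor categories. It therefore preserves adjunctions and semiorthogonal decompositions. By Lemmas~\ref{dual}(2) and~\ref{conservative}, it preserves saturated modules and their faithfulness.
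\end{Remark}

\section{Null modules and the matching theorem}\label{nullsec}

The following statement replaces Thomason's extension theorem.

\begin{Theorem}\label{matching}
Let $U_+$ and $U_-$ be bases with a common localization $U_0$. Let $M_\pm$ be rigid monoidal categories over $U_\pm$, and let
\[
\Phi:\RMod_{(M_+)_{U_0}}\simeq\RMod_{(M_-)_{U_0}}
\]
be a $\Cat_{U_0}$-linear equivalence. Then there are faithful saturated $M_\pm$-modules $D_\pm$ with $\Phi((D_+)_{U_0})\simeq(D_-)_{U_0}$.
\end{Theorem}

We will deduce it from Propositions~\ref{idem} and~\ref{SB}. Until then, all modules are saturated modules over a fixed rigid monoidal category $M$.

\subsection{Embeddings}

\begin{Lemma}\label{retract}
If $B$ is a retract of $F$, then $B$ embeds fully faithfully into a module tiled by two copies of $F$.
\end{Lemma}

\begin{proof}
Choose $i:B\to F$ and $r:F\to B$ with $ri\simeq\id$. The identity of $r$ and the equivalence $rir\simeq r$ give maps $\id\to r^Rr\leftarrow ir$. Let $\Theta\in\End_M(F)$ be their fiber product. The identity of $i$ and the equivalence $i\simeq iri$ define a map $\sigma:i\to\Theta i$. We claim that
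\[
j:B\to(\id_F\downarrow\Theta),\qquad b\mapsto(ib,ib,\sigma_b),
\]
is fully faithful.

Fix $b,b'\in B$. Let $H$ and $L$ be the cohomology of $\Hom(b,b')$ and of $\Hom(ib,ib')$. The functors $i$ and $r$ give maps $\iota:H\to L$ and $\rho:L\to H$ with $\rho\iota=1$. Since $\rho$ is surjective, the cohomology of $\Hom(ib,\Theta ib')$ is $L\times_HL$. The complex $\Hom(jb,jb')$ is the fiber of a map which on cohomology is
\[
L\oplus L\to L\times_HL,\qquad(s,t)\mapsto(s-t,\ s-\iota\rho t).
\]
This map is surjective, since $(\beta,\gamma)$ is the image of $(\gamma,\gamma-\beta)$. Its kernel is the image of the injection $(\iota,\iota):H\to L\oplus L$. The claim follows.
\end{proof}

\begin{Lemma}\label{length}
Suppose that $\id_B$ is an iterated cone of $\ell$ endofunctors, each of which factors through $A$. Then $B$ embeds fully faithfully into a module tiled by $2\ell$ copies of $A$.
\end{Lemma}

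\begin{proof}
Let $h_s=f_sg_s$ with $g_s:B\to F_s$ and $f_s:F_s\to B$ for $s=1,2$. A map $h_1\to h_2$ defines a functor $B\to(f_1\downarrow f_2)$. Its composite with the cone functor $(f_1\downarrow f_2)\to B$ is the cone of $h_1\to h_2$. By induction, $\id_B$ factors through a module tiled by $\ell$ copies of $A$. Now apply Lemma~\ref{retract}.
\end{proof}

\begin{Definition}
A saturated module $B$ is \emph{null} if $[\id_B]=0$ in $K_0(\End_M(B))$.
\end{Definition}

If $B$ is null, every functor which factors through $B$ has class zero in $K_0$ of its functor category. Hence a retract of a null module is null. A module tiled by null modules is also null, since its identity has a filtration whose graded pieces factor through the tiles.

\begin{Proposition}\label{embed}
Let $A$ be faithful and let $B$ be null. Then $B$ embeds fully faithfully into a module tiled by copies of $A$.
\end{Proposition}

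\begin{proof}
The functors $M\to A\to M$ generate $\End_M(M)=M$, and the functors $B\to M\to B$ generate $\End_M(B)$. So the iterated cones of functors $B\to A\to B$ form a dense triangulated subcategory of $\End_M(B)$. It contains $\id_B$ by Theorem~\ref{quoted}(1), and Lemma~\ref{length} applies.
\end{proof}

\subsection{Commensurability}

\begin{Definition}
We write $A\approx A'$ if, for some $n\ge1$, there is a module which is tiled by $n$ copies of $A$ and also tiled by $n$ copies of $A'$.
\end{Definition}

\begin{Lemma}\label{reglue}
If $A$ and $A'$ are both tiled by $C_1,\dots,C_m$, then $A\approx A'$.
\end{Lemma}

\begin{proof}
The case $m=1$ is trivial. Let $m=2$, so that $A=\Gl(\phi)$ and $A'=\Gl(\psi)$ with $\phi,\psi:Y\to Z$. Take copies $Y_1,Y_2$ of $Y$ and $Z_1,Z_2$ of $Z$. Let $W$ be the gluing along
\[
\begin{pmatrix}\phi&\psi\\ \psi&\phi\end{pmatrix}:Y_1\oplus Y_2\to Z_1\oplus Z_2.
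\]
We have $W=\langle Y_1,Y_2,Z_2,Z_1\rangle$. By \eqref{mut}, $W$ is tiled by $\langle Y_1,Z_1\rangle$ and $\langle Y_2,Z_2\rangle$, which are copies of $A$. We also have $W=\langle Y_1,Y_2,Z_1,Z_2\rangle$. So $W$ is tiled by $\langle Y_1,Z_2\rangle$ and $\langle Y_2,Z_1\rangle$, which are copies of $A'$.

Let $m>2$. Write $A=\Gl(\phi:Y\to Z)$ and $A'=\Gl(\phi':Y\to Z')$, where $Y=C_1$ and both $Z$ and $Z'$ are tiled by $C_2,\dots,C_m$. By induction there is a module
\[
V=\langle Z_n,\dots,Z_1\rangle=\langle Z'_n,\dots,Z'_1\rangle
\]
with $Z_s\simeq Z$ and $Z'_s\simeq Z'$. Glue $Y^{\oplus n}$ to $V$ along the functor which maps the summand $Y_s$ into $Z_s$ by $\phi$. The result is $\widetilde A=\langle Y_1,\dots,Y_n,Z_n,\dots,Z_1\rangle$. By repeated use of \eqref{mut}, it is tiled by the $n$ modules $\langle Y_s,Z_s\rangle\simeq A$. In the same way, $\phi'$ gives a module $\widetilde A'$ tiled by $n$ copies of $A'$. Both $\widetilde A$ and $\widetilde A'$ are tiled by $Y^{\oplus n}$ and $V$. The case $m=2$ gives $\widetilde A\approx\widetilde A'$, and hence $A\approx A'$.
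\end{proof}

The relation $\approx$ is transitive. Indeed, let $W$ be tiled by $m$ copies of $A$ and by $m$ copies of $B$, and let $W'$ be tiled by $n$ copies of $B$ and by $n$ copies of $C$. Lemma~\ref{reglue} gives $W^{\oplus n}\approx W'^{\oplus m}$, so $A\approx C$. The relation is also compatible with adding a direct summand.

Thus the equivalence classes $[A]$ form a commutative monoid under $\oplus$. By Lemma~\ref{reglue}, the class of a module is the sum of the classes of its tiles. In particular, if $B$ embeds fully faithfully into $F$, then $[F]=[B]+[W]$, where $W$ is the orthogonal complement.

\begin{Proposition}\label{idem}
There is a nonzero null $E\in\Cat_\QQ$ with $E\oplus E\approx E$.
\end{Proposition}

\begin{proof}
Let $Q$ be as in Proposition~\ref{krah}. The iterated cones of objects of the form $h\oplus h[1]$ are dense in $\End_\QQ(Q)$. By Theorem~\ref{quoted}(1), $\id_Q$ is an iterated cone of some number $\ell$ of such objects.

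For $n\ge1$, let $\delta:\End_\QQ(Q)\to\End_\QQ(Q^{\oplus n})$ be the exact functor sending $h$ to the diagonal matrix with entries $h$. Let $J(h)$ be the matrix all of whose entries are $h$. It factors through $Q$, and it has $\delta(h)$ as a direct summand. The cone of the idempotent of $J(h)$ which projects onto the other summand is $\delta(h\oplus h[1])$. Therefore $\delta(\id_Q)$, which is the identity of $Q^{\oplus n}$, is an iterated cone of $2\ell$ functors factoring through $Q$.

By Lemma~\ref{length}, $Q^{\oplus n}$ embeds into a category tiled by $m=4\ell$ copies of $Q$. The number $m$ does not depend on $n$, so we may take $n=2m$. We obtain $m[Q]=2m[Q]+[W]$ with $W$ null. Put $E=Q^{\oplus m}\oplus W$. Then
\[
2[E]=(2m[Q]+[W])+[W]=m[Q]+[W]=[E].\qedhere
\]
\end{proof}

\begin{Proposition}\label{SB}
Let $A$ and $B$ be faithful null modules with $2[A]=[A]$ and $2[B]=[B]$. Then $A\approx B$.
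\end{Proposition}

\begin{proof}
By Proposition~\ref{embed}, $[A]=m[A]=[B]+[W]$ for some $m\ge1$ and some $W$. Hence $[A]+[B]=2[B]+[W]=[A]$. By symmetry, $[A]+[B]=[B]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{matching}]
Put $E_\pm=E\otimes_\QQ M_\pm$, with $E$ as in Proposition~\ref{idem}. These modules are null, and $E_\pm\oplus E_\pm\approx E_\pm$. They are faithful because $\QQ$ is a summand of $\Hom(e,e)$ for any nonzero $e\in E$. The same properties hold after restriction to $U_0$, and they are preserved by $\Phi$ (Remark~\ref{invariance}). By Proposition~\ref{SB}, there is an $(M_-)_{U_0}$-module $W$ which is tiled by $n\ge1$ copies of $(E_-)_{U_0}$ and also by $n$ copies of $\Phi((E_+)_{U_0})$.

We claim that a module tiled by $n$ copies of $(E_-)_{U_0}$ extends to an $M_-$-module tiled by $n$ copies of $E_-$. By induction on $n$, we may write it as $\Gl(\phi)$ with
\[
\phi\in\Fun_{(M_-)_{U_0}}((E_-)_{U_0},Z_{U_0})\simeq\Fun_{M_-}(E_-,Z)_{U_0},
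\]
where $Z$ is tiled by $n-1$ copies of $E_-$. Since $(E_-)_{U_0}$ is null, $[\phi]=0$. By Theorem~\ref{quoted}(1) and (3), $\phi$ is the restriction of a functor $\widetilde\phi:E_-\to Z$. Then $\Gl(\widetilde\phi)$ is the required extension.

Let $D_-$ be such an extension of $W$. The module $\Phi^{-1}(W)$ is tiled by copies of $(E_+)_{U_0}$, so in the same way it extends to an $M_+$-module $D_+$. Both extensions are faithful, because they contain faithful submodules.
\end{proof}

\section{A saturated category supported at a point}\label{pointsec}

To pass from Zariski covers to \'etale covers we need the following tool. In this section $R=\QQ[x]$, degrees are cohomological, and tensor products obey the Koszul sign rule.

\begin{Proposition}\label{point}
There is a nonzero smooth and proper $T\in\Cat_R$ with $T_{R[x^{-1}]}=0$.
\end{Proposition}

This runs against the expectation of \cite{BOR} that nonvanishing is an open condition in smooth and proper families, so we give the proof in detail. We construct $T$ by gluing over a projective line whose coordinate has degree two. Put
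\[
K_+=\QQ[u],\qquad K_-=\QQ[v],\qquad K_0=\QQ[u,v]/(uv-1),\qquad |u|=2,\quad |v|=-2.
\]

\begin{Construction}
Define two dg $R$-algebras by
\begin{align*}
A_+&=R\langle a,c\rangle/(a^2,\ ac+ca-1),& |a|&=-1,\ |c|=1,& da&=x,\ dc=0,\\
A_-&=R\langle e\rangle,& |e|&=-1,& de&=x.
\end{align*}
The elements $u=-4c^2$ and $v=e^2$ are central cocycles, so $A_\pm$ is an algebra over $R\otimes K_\pm$. It is perfect as a module over $R\otimes K_\pm$, with basis $1,c,a,ca$ and $1,e$ respectively.

Let $\Lambda=K_0\langle c\rangle/(c^2+u/4)$. This graded Clifford algebra is Azumaya over $K_0$, so tensoring with $\Perf(\Lambda)$ is an autoequivalence of $\Cat_{K_0}$. In $A_+[u^{-1}]$, the element $e=a-\frac12c^{-1}$ satisfies $de=x$, $ec+ce=0$ and $e^2=-\frac14c^{-2}=u^{-1}$. Hence
\begin{equation}\label{cliff}
A_+[u^{-1}]\simeq A_-[v^{-1}]\otimes_{K_0}\Lambda.
\end{equation}
\end{Construction}

Up to rescaling $u$, the algebra $A_+$ is the endomorphism algebra of the Koszul matrix factorization of $ux^2$ (cf.\ \cite{Dy}). Formula \eqref{cliff} was suggested by the Legendre transform of Kapustin and Rozansky \cite{KR}.

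\begin{Lemma}\label{Asmooth}
The algebras $A_+$ and $A_-$ are smooth over $R$.
\end{Lemma}

\begin{proof}
The algebra $A_-$ is semifree on one generator, so it is smooth. Write $A=A_+$ and $A^e=A\otimes_RA^{op}$.

The quotient $A/x$ is the graded matrix algebra $\End_{K_+}(\QQ[c])$, where $a$ acts by $1\mapsto0$ and $c\mapsto1$. It is therefore smooth over $\QQ$. Thus $A/x$ is perfect over $A^e/x$, and hence over $A^e$. It follows that the cone of $x^2:A\to A$ is a perfect $A^e$-module. It suffices to show that $x^2$ is zero in $H^0\Hom_{A^e}(A,A)$, because $A$ is then a retract of this cone.

Let $\theta$ be the $R$-linear derivation of degree $-2$ with $\theta(a)=0$ and $\theta(c)=a$; it respects both relations. On the generators one checks that $[d,\theta]=[xa,-]$. In the Hochschild cochain complex, the differential of the $0$-cochain $xa$ is $x^2\pm[xa,-]$. The differential of the derivation $\theta$ is $\pm[d,\theta]$. So $x^2$ is the differential of $xa\pm\theta$ for a suitable sign.
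\end{proof}

\begin{proof}[Proof of Proposition~\ref{point}]
Apply Theorem~\ref{matching} with $M_\pm=\Perf(K_\pm)$ and $\Phi=\Perf(\Lambda)\otimes(-)$. We obtain nonzero smooth and proper dg $K_\pm$-algebras $\Delta_\pm$ such that $\Lambda\otimes_{K_0}\Delta_+[u^{-1}]$ and $\Delta_-[v^{-1}]$ are Morita equivalent over $K_0$. Put $B_\pm=A_\pm\otimes_{K_\pm}\Delta_\pm$. By \eqref{cliff}, $B_+[u^{-1}]$ and $B_-[v^{-1}]$ are Morita equivalent over $R\otimes K_0$.

Each $B=B_\pm$ is perfect over $R\otimes K_\pm$. It is also smooth over $R$. Indeed, omitting the signs, the $B$-bimodule $A\otimes_K(\Delta\otimes_K\Delta^{op})$ is induced from the $A$-bimodule $A$, so it is perfect by Lemma~\ref{Asmooth}. Since $\Delta$ is perfect over $\Delta\otimes_K\Delta^{op}$, the bimodule $A\otimes_K\Delta=B$ is perfect too.

Let $\mathcal{U}_\pm=\Mod_{B_\pm}$, let $\mathcal{U}_0$ be their common localization, and put
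\[
\mathcal{T}=\mathcal{U}_+\times_{\mathcal{U}_0}\mathcal{U}_-.
\]
The projections $j_s^*:\mathcal{T}\to\mathcal{U}_s$, for $s\in\{+,-,0\}$, have fully faithful colimit-preserving right adjoints $j_{s*}$. The category $\mathcal{T}$ is nonzero because $B_+/x$ is a graded matrix algebra over $\Delta_+$. It vanishes after inverting $x$ because $x$ is a coboundary in $A_\pm$. Let $T$ be its subcategory of compact objects.

\vspace{1mm}
{\it Compact generation.}
An object with compact components is compact. By Theorem~\ref{quoted}(1) and (3), there is such an object $G$ with $j_+^*G=B_+\oplus B_+[1]$. Suppose that $Y$ is right orthogonal to $(B_+/u,0)$, $(0,B_-/v)$ and $G$. The first two conditions say that $u$ and $v$ are invertible on the respective components, so $Y\simeq j_{0*}j_0^*Y$. The third then gives $j_0^*Y=0$. Thus $\mathcal{T}=\Ind T$, and the objects of $T$ have compact components.

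\vspace{1mm}
{\it Properness.}
A mapping complex in $T$ has the form $H_+\times_{H_0}H_-$, where $H_\pm$ is perfect over $R\otimes K_\pm$ and $H_0=H_+[u^{-1}]=H_-[v^{-1}]$. The cohomology of $H_+$ is a finitely generated graded $R[u]$-module. It vanishes in very negative degrees and maps isomorphically to that of $H_0$ in very positive degrees. The opposite statements hold for $H_-$. All these cohomology groups are finitely generated over $R$. Hence the fiber product has bounded and finitely generated cohomology, so it is perfect over $R$.

\vspace{1mm}
{\it Smoothness.}
Put $L_s=j_{s*}j_s^*$, so that $\id\simeq L_+\times_{L_0}L_-$. Every colimit-preserving $R$-linear endofunctor $F$ of $\mathcal{T}$ is therefore functorially a finite limit of the functors $L_sFL_t$. By adjunction,
\[
\Hom(\id,L_sFL_t)\simeq\Hom(j_s^*j_{t*},\ j_s^*Fj_{t*}).
\]
So it suffices to show that each $j_s^*j_{t*}:\mathcal{U}_t\to\mathcal{U}_s$ is given by a perfect bimodule.

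Unless $\{s,t\}=\{+,-\}$, this bimodule is the diagonal of $B_\pm$, possibly localized on one or both sides. It is perfect by the smoothness of $B_\pm$.

For $(s,t)=(+,-)$, it is the bimodule $N$ giving the Morita equivalence, viewed as a module over $S=B_+\otimes_RB_-^{op}$. Put $S^\circ=B_+[u^{-1}]\otimes_RB_-[v^{-1}]^{op}$. Then $N$ is perfect over $S^\circ$, by the case $s=t=0$. Since the equivalence is $K_0$-linear, $N$ is restricted from $S^\circ/w$, where $w=u\otimes v-1$. Hence $N$ is a retract of the cone of $w:N\to N$, which lies in the thick subcategory generated by $S^\circ/w$. But $S^\circ/w\simeq S/w$ is perfect over $S$. So $N$ is perfect over $S$. The case $(s,t)=(-,+)$ is symmetric.
\end{proof}

\begin{Corollary}\label{support}
Let $Z\subset U$ be the zero locus of functions $h_1,\dots,h_n$ on a scheme $U$. Put $T_h=h_1^*T\otimes_U\dots\otimes_Uh_n^*T$. For every rigid monoidal category $M$ over $U$, the module $T_h\otimes_UM$ is a rigid generator of $(\sMod_M)_{[Z]}$.
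\end{Corollary}

\begin{proof}
The mapping complexes of $T$ are supported at the origin, and they are not all zero. So those of $T_h$ are supported on $Z$, and one of them has support exactly $Z$. By Theorem~\ref{quoted}(2) and (3), $I(T_h)=\Perf(U)_{[Z]}$ and $I(T_h\otimes_UM)=M_{[Z]}$. Now apply Proposition~\ref{morita}(1).
\end{proof}

\section{The local-to-global principle}\label{ltgsec}

We first treat Zariski covers.

\begin{Proposition}\label{zariski}
A sheaf of $2$-categories which is Zariski locally rigid is rigid.
\end{Proposition}

\begin{proof}
By induction on the size of a finite open cover, we may assume that $X=U_+\cup U_-$ with $U_\pm$ quasi-compact and $\CC|_{U_\pm}\simeq\sMod_{M_\pm}$. Over $U_0=U_+\cap U_-$ the two descriptions differ by an equivalence $\Phi$. Theorem~\ref{matching} gives objects $D_\pm\in\CC(U_\pm)$ which agree over $U_0$. They glue to an object of $\CC(X)$. It is a rigid generator by Proposition~\ref{morita}(2) and Lemma~\ref{local}.
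\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
By Proposition~\ref{zariski} we may work Zariski locally on $X$. By the local structure of \'etale morphisms, we may then assume that $X=\operatorname{Spec}S$ and that $\CC|_{X'}\simeq\sMod_M$, where $M$ is rigid and
\[
X'=\operatorname{Spec}\,(S[t]/f)[g^{-1}]\longrightarrow X
\]
is a surjective standard \'etale morphism. Here $f,g\in S[t]$, and $f$ is monic of degree $n\ge1$.

\vspace{1mm}
{\it Step 1: a finite cover.}
Let $q:P=\operatorname{Spec}S[t_1,\dots,t_n]\to X$ be the projection. Let $h_1,\dots,h_n$ be the coefficients of $f(t)-\prod_i(t-t_i)$, and let $Z\subset P$ be their zero scheme. The ring $S[t_1,\dots,t_n]$ is free of rank $n!$ over the polynomial ring $S[h_1,\dots,h_n]$. So the Koszul complex of the $h_i$ resolves $\OO_Z$, and $\OO_Z$ is free of rank $n!$ over $S$.

Let $P_i\subset P$ be the open subset where $g(t_i)$ is invertible, and put $Z_i=Z\cap P_i$. Over each geometric point of $X$, some root of $f$ is not a root of $g$. Hence the $Z_i$ cover $Z$. The assignment $t\mapsto t_i$ defines an $X$-morphism $Z_i\to X'$.

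\vspace{1mm}
{\it Step 2: a generator along $Z$.}
We claim that the sheaf $\mathfrak{D}=(\CC|_P)_{[Z]}$ on $P$ is rigid.

The graph of $Z_i\to X'$ is open and closed in $X'\times_XZ_i$. Remove its complement from $X'\times_XP_i$, and call the resulting scheme $N_i$. Then $N_i\to P_i$ is \'etale and is an isomorphism over $Z_i$. Since $N_i$ maps to $X'$, Corollary~\ref{support} gives a rigid generator of $\mathfrak{D}$ over $N_i$. It vanishes away from $Z_i$. By Nisnevich descent, it glues with the zero object over $P_i\setminus Z_i$ to an object of $\mathfrak{D}(P_i)$. This object is a rigid generator by Lemma~\ref{local}.

Over $P\setminus Z$ the sheaf $\mathfrak{D}$ is zero. Thus $\mathfrak{D}$ is Zariski locally rigid, and Proposition~\ref{zariski} gives a rigid generator $G\in\mathfrak{D}(P)\subset\CC(P)$.

\vspace{1mm}
{\it Step 3: the direct image.}
Suppose that $V\to X$ factors through $X'$. Then $q^*:\CC(V)\to\CC(P\times_XV)$ has a right adjoint $q_*$, namely restriction of scalars, and this adjoint commutes with base change in $V$. Therefore the objects $q_*(G|_{P\times_XV})$ descend to an object $H\in\CC(X)$. By Lemma~\ref{local} and Proposition~\ref{morita}(2), it remains to prove that the $M$-module $H_{X'}$ is saturated and faithful.

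Put $P'=P\times_XX'$ and $Z'=Z\times_XX'$, and form $T_h\in\Cat_{P'}$. We first check that $T_h$ is saturated and faithful as an object of $\Cat_{X'}$. It is smooth over $X'$, because it is smooth over $P'$ and the diagonal of $P'$ over $X'$ is perfect. Since $P'$ is affine, the mapping complexes of $T_h$ generate the same thick subcategory of $\Perf(P')$ as $\OO_{Z'}$. This sheaf is free of rank $n!$ over $X'$, so $T_h$ is proper and faithful over $X'$. It follows that
\[
A=T_h\otimes_{X'}M\simeq T_h\otimes_{P'}M_{P'}
\]
is a faithful saturated $M$-module.

By Corollary~\ref{support}, $A$ is also a rigid generator of $\mathfrak{D}$ over $P'$. Put $N=\End_{M_{P'}}(A)$. As $G_{P'}$ is another rigid generator, Proposition~\ref{morita}(2) gives $G_{P'}\simeq L\otimes_NA$ for a faithful saturated $N$-module $L$. The module $H_{X'}$ is $L\otimes_NA$ with scalars restricted to $M$. Hence
\[
\Fun_M(H_{X'},-)\simeq\Fun_N(L,\Fun_M(A,-)).
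\]
Both functors on the right-hand side are $\Cat_{X'}$-linear, preserve colimits and are conservative. By Lemmas~\ref{dual}(2) and~\ref{conservative}, $H_{X'}$ is saturated and faithful.
\end{proof}

\section{Azumaya monoidal categories and deformation theory}\label{azsec}

\subsection{Twisted sheaves of categories}
The sheaf of groups $B^2\Gm$ acts on the sheaf $U\mapsto\Cat_U$: a gerbe acts by the tensor product with its category of twisted perfect complexes. A class $\alpha\in H^3_{\et}(X,\Gm)$ is represented by a $B^2\Gm$-torsor, and $\Cat^\alpha$ is the associated sheaf of $2$-categories.

\begin{proof}[Proof of Theorem~\ref{main2}]
\'Etale locally, $\Cat^\alpha$ is $\sMod_{\Perf(U)}$. By Theorem~\ref{main1} it has a rigid generator $G$, so $\Cat^\alpha\simeq\sMod_M$ with $M=\End(G)$ rigid. By Proposition~\ref{morita}(2), $G$ is locally a smooth and proper category $D$ with no zero fiber.

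Locally we have $M\simeq\End(D)\simeq D\otimes D^\vee$. This category is smooth and proper with no zero fiber. The functor $M\otimes M^{\textup{rev}}\to\End(M)$ is locally the equivalence $\End(D)\otimes\End(D^\vee)\simeq\End(D\otimes D^\vee)$. All these conditions are \'etale local, so $M$ is Azumaya.
\end{proof}

Call a monoidal category over $X$ \emph{locally trivial} if \'etale locally it is $\End(D)$ for a faithful saturated category $D$. Such a monoidal category is rigid and Azumaya. Call $M$ and $M'$ \emph{Morita equivalent} if $\sMod_M\simeq\sMod_{M'}$. Let $\mathcal{P}ic$ be the \'etale sheaf of Picard spectra of $\Perf(-)$. Its homotopy sheaves are $\pi_0=\ZZ$ and $\pi_1=\Gm$.

\begin{Corollary}\label{classify}
Morita equivalence classes of locally trivial monoidal categories over $X$ are in bijection with $H^2_{\et}(X,\mathcal{P}ic)$.
\end{Corollary}

\begin{proof}
By Theorem~\ref{main1} and Proposition~\ref{morita}(2), these classes correspond to the \'etale forms of the sheaf of $2$-categories $U\mapsto\Cat_U$. Its automorphisms are the invertible objects of $\Cat_U$. These are \'etale locally trivial by \cite{To}, so they form the sheaf $B\mathcal{P}ic$. The forms are thus classified by $H^1_{\et}(X,B\mathcal{P}ic)=H^2_{\et}(X,\mathcal{P}ic)$.
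\end{proof}

\subsection{Deformations of categorified sheaves}
Let $\Pr^\alpha(X)$ denote the category of $\alpha$-twisted sheaves of presentable categories on $X$. It is defined like $\Cat^\alpha(X)$, starting from the \'etale sheaf $U\mapsto\Mod_{\QC(U)}(\Pr)$. For $\alpha=0$ it underlies the $(\infty,2)$-category of categorified sheaves studied in \cite{Iw}.

\begin{Corollary}\label{deform}
The following hold.
\begin{enumerate}
\item With $\alpha$ and $M$ as in Theorem~\ref{main2}, we have $\Pr^\alpha(X)\simeq\RMod_{\Ind M}(\Pr)$.
\item Let $X$ be a scheme over a field $k$ of characteristic zero, and let $S$ be an Artin local $k$-algebra with residue field $k$. Let $\alpha\in H^3_{\et}(X_S,\Gm)$ be a class with a trivialization over $X$. Then there are a faithful saturated $D\in\Cat_X$ and a rigid monoidal category $M_S$ over $X_S$ such that
\[
(M_S)_X\simeq\End_X(D)\qquad\text{and}\qquad{\Pr}^\alpha(X_S)\simeq\RMod_{\Ind M_S}(\Pr).
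\]
The monoidal category $\End_X(D)$ is Morita equivalent to $\Perf(X)$.
\end{enumerate}
\end{Corollary}

\begin{proof}
(1) Let $G$ be the rigid generator with $M=\End(G)$. The tensor product with $\Ind G$ over $\Ind M$ is a morphism of sheaves from $\Ind M$-modules to $\Pr^\alpha$. Locally it is given by the Ind-completion of an invertible bimodule, so it is an equivalence.

(2) Apply Theorem~\ref{main2} and (1) to $X_S$. The trivialization of $\alpha$ over $X$ identifies $G|_X$ with a rigid generator $D$ of $\sMod_{\Perf(X)}$. The assertions about $D$ follow from Proposition~\ref{morita}(2).
\end{proof}

For $S=k[\epsilon]/(\epsilon^2)$, part (2) applies to every class in $H^3(X,\OO_X)$.

\end{document}
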